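\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,booktabs}
\usepackage[ruled,section]{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\CONGEST}{\textsf{CONGEST}}
\newcommand{\LOCAL}{\textsf{LOCAL}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\slack}{slack}
\DeclareMathOperator{\sgn}{sgn}

\title{Fractional Dual Steps:\\ $(1-\eps)$-Approximate Weighted Matching in\\
$O(\log\Delta/\log\log\Delta)$ CONGEST Rounds}
\author{Claude}
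\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study maximum weight matching in general graphs in the \CONGEST{} model.
We give a randomized algorithm that finds a matching of expected weight at
least $1-\eps$ times the optimum in
$\poly(\eps^{-1})\cdot\log\Delta/\log\log\Delta$ rounds, where $\Delta$ is the
maximum degree. The bound depends neither on the number $n$ of vertices nor on
the weights. For every fixed $\eps$ it matches the lower bound of Kuhn,
Moscibroda and Wattenhofer. The previous bound, due to Huang and Su
(PODC 2023), was $\poly(\eps^{-1},\log n)$. The optimal number of rounds was
known for unweighted graphs, and for weighted graphs with ratio $1/2-\eps$
(Bar-Yehuda--Censor-Hillel--Ghaffari--Schwartzman, PODC 2017). We also give a
deterministic algorithm with $\poly(\eps^{-1})\cdot(\log^2\Delta+\log^*n)$
rounds.

Both results follow from a reduction to $\poly(\eps^{-1})$ runs of any
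constant-factor algorithm for unweighted matching. The reduction is a variant
of Edmonds' algorithm that makes no global decisions. Vertex duals move by
fractional amounts, blossom duals are rounded to even integers, and the
rounding errors are absorbed into the edge weights.
\end{abstract}
\tableofcontents
\newpage

\section{Introduction}

Let $G=(V,E,w)$ be a graph with $n$ vertices, maximum degree at most $\Delta$,
and positive edge weights. For a graph or edge set $F$, let $\mu_w(F)$ be the
largest weight of a matching in $F$, and let $\mu(F)$ be the largest
cardinality. A matching $M$ is a \emph{$(1-\eps)$-approximate maximum weight
matching}, or $(1-\eps)$-MWM, if $w(M)\ge(1-\eps)\mu_w(G)$.

We study this problem in the \CONGEST{} model, in which $G$ is also the
communication network. In each synchronous round, every vertex may send
$O(\log n)$ bits to each neighbor. Initially a vertex knows the weights of its
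own edges, and at the end it must know its partner, if it has one.\footnote{As
usual, identifiers and weights are positive integers of $O(\log n)$ bits, and
the vertices know $\eps$, $\Delta$ and a polynomial upper bound on $n$. We
assume $\Delta\ge4$. Random bits are private. Logarithms are binary.} The
\LOCAL{} model is the same, but with messages of unbounded size. Kuhn,
Moscibroda and Wattenhofer~\cite{KMW16} showed that, as a function of $\Delta$,
any constant-factor approximation needs $\Omega(\log\Delta/\log\log\Delta)$
rounds. Their bound holds for randomized \LOCAL{} algorithms on unweighted
graphs.

Early algorithms for weighted graphs obtained constant ratios in $\polylog n$
rounds~\cite{WW04}, and Lotker, Patt-Shamir and Pettie~\cite{LPP15} reached
ratio $1/2-\eps$ in $O_\eps(\log n)$ rounds. Bar-Yehuda, Censor-Hillel,
Ghaffari and Schwartzman~\cite{BCGS17} then matched the lower bound in two
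cases. In $O_\eps(\log\Delta/\log\log\Delta)$ rounds they obtain ratio $1-\eps$
without weights, and ratio $1/2-\eps$ with weights.

Better ratios for weighted graphs have needed more rounds. With largest weight
$W$, Ahmadi, Kuhn and Oshman~\cite{AKO18} obtain ratio $1-\eps$ in bipartite
graphs and $2/3-\eps$ in general graphs, deterministically, in
$O_\eps(\log W+\log^2\Delta+\log^*n)$ rounds. Faour, Fuchs and
Kuhn~\cite{FFK21} reached ratio $1-\eps$ in general graphs in
$2^{O(1/\eps)}\polylog n$ rounds. Huang and Su~\cite{HS23} improved this to
$\poly(\eps^{-1},\log n)$, building on the unweighted algorithm of Fischer,
Mitrovi\'c and Uitto~\cite{FMU22}. With unbounded messages, Harris~\cite{Har19}
obtains ratio $1-\eps$ for fixed $\eps$ in $\widetilde O(\log\Delta)$
randomized rounds or $\widetilde O(\log^2\Delta+\log^*n)$ deterministic rounds.

This leaves the following question. Can a $(1-\eps)$-MWM of a general graph be
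found, with small messages, as quickly as a constant-factor approximation in an
unweighted graph? We show that it can, up to a factor of $\poly(\eps^{-1})$.

\begin{theorem}\label{thm:main}
For every $0<\eps\le1/2$, there are \CONGEST{} algorithms that compute, in a
general weighted graph,
\begin{enumerate}[label=\textup{(\roman*)}]
\item a random matching $M$ with $\E[w(M)]\ge(1-\eps)\mu_w(G)$ in
$\poly(\eps^{-1})\cdot\log\Delta/\log\log\Delta$ rounds;
\item a $(1-\eps)$-MWM, deterministically, in
$\poly(\eps^{-1})\cdot(\log^2\Delta+\log^*n)$ rounds.
\end{enumerate}
\end{theorem}

Both parts come from one reduction. Fix a constant $0<c\le1$. A \emph{coarse
matcher} is a \CONGEST{} algorithm that, when run on the network $(V,F)$ for
any $F\subseteq E$, returns a matching of expected cardinality at least
$c\,\mu(F)$.

\begin{theorem}\label{thm:reduction}
Suppose that there is a coarse matcher with $T$ rounds. Then for every
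$0<\eps\le1/2$, a matching of expected weight at least $(1-\eps)\mu_w(G)$ can
be computed in $\poly(\eps^{-1})\cdot(T+1)$ rounds. If the matcher is
deterministic, then a $(1-\eps)$-MWM can be computed deterministically in
$\poly(\eps^{-1})\cdot(T+\log^*n)$ rounds.
\end{theorem}

\paragraph{Fractional dual steps.}
A phase of Edmonds' algorithm~\cite{Edm65} grows alternating trees from the
free vertices. It then lowers the duals of the outer vertices and raises the
duals of the inner vertices, all by the same amount. Even an approximate step
of this form cannot be found locally. In a two-colored bipartite graph of
bounded degree it would yield a nearly minimum vertex cover, which takes
$\Omega(\log n)$ rounds by a theorem of G\"o\"os and Suomela~\cite{GS14}.
Concretely, the trees must be cut off at some depth, and neighboring trees must
agree on that depth.

We average over all the cut-off depths $1,\dots,h$. The dual change then fades
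linearly with the depth, a typical matched edge gains only $1/h$ in slack, and
no agreement is needed. Section~\ref{sec:step} computes such a
\emph{fractional dual step}. The search there also needs no global test for
termination. An edge that has waited too long to be processed expires, and we
show that the expired edges contain no large matching.

\paragraph{Rounding the blossom duals.}
Fractional steps create a new difficulty. The dual of an inner blossom has to
decrease, but it may be smaller than the required decrease. Truncating it can
cause an error as large as the step itself, and this can recur in every phase.
We keep all blossom duals even by rounding each change up or down, and we add
the rounding error to the weights of the edges inside the blossom. Each blossom
chooses the direction that keeps the sum of the squared errors smaller. Over
$P$ phases the error then grows like $\sqrt P$, while the weights are scaled in
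proportion to $P$. This handles weights of bounded \emph{aspect ratio}, the
ratio of the largest weight to the smallest (Section~\ref{sec:bounded}).

\paragraph{Weight reduction.}
Section~\ref{sec:weights} removes the dependence on the weights with two known
tools. The shifting argument of Gupta and Peng~\cite{GP13} gives edge-disjoint
instances of aspect ratio $\eps^{-O(1/\eps)}$, which can be solved in parallel.
Within each instance, a lemma of Chen~\cite{Che26a}, which sharpens the
matching composition of~\cite{BCD25}, assembles a solution from windows of
aspect ratio $O(\eps^{-1})$.

\paragraph{Relation to earlier techniques.}
Our search is a variant of the parallel depth-first search of~\cite{FMU22}, in
the alternating-tree form of Mitrovi\'c, Mukherjee, Sankowski and
Sheu~\cite{MMSS25}. The labels, the overtaking of subtrees, the pausing of
large trees and the resulting size bound come from these papers. Driving the
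search by an approximate matching algorithm, and ignoring the few edges it
misses, is due to~\cite{FMU22} and to Mitrovi\'c and Sheu~\cite{MS25}. Relaxed
complementary slackness is standard; see Duan and Pettie~\cite{DP14}. Huang and
Su~\cite{HS23} also keep blossoms small and modify weights to absorb errors.
Related primal--dual reductions for dynamic and streaming algorithms appear
in~\cite{BC26,Che26b}. Our contribution is the fractional step together with
the rounding of blossom duals, which make the primal--dual method local.

\paragraph{Tightness and limitations.}
By~\cite{KMW16}, Theorem~\ref{thm:main}(i) has the optimal dependence on
$\Delta$ for every fixed $\eps$. Its guarantee is in expectation. By Markov's
inequality, running it with accuracy $\eps p$ gives a $(1-\eps)$-MWM with
probability at least $1-p$. We have not optimized the exponent of $\eps^{-1}$,
which is in the hundreds. We do not claim that the term $\log^2\Delta$ in
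part~(ii) is optimal; it is the running time of the matcher we use.

\paragraph{Applications.}
On graphs of arboricity $\alpha$, the degree $\Delta$ can be replaced by
$\alpha$ in both bounds. In particular, $\poly(\eps^{-1})$ randomized rounds
suffice on planar graphs. See Section~\ref{sec:applications}.

\section{Computing a Fractional Dual Step}\label{sec:step}

In this section we define fractional dual steps and show how to compute them.
Weights play no role here.

We treat both cases of Theorem~\ref{thm:reduction} together. Put $\tau=T+1$ in
the randomized case and $\tau=T+\log^*n$ in the deterministic case, where all
expectations can be dropped. We use two standard facts. First, disjoint
connected sets of at most $S$ vertices can, in parallel and in $\poly(S)$
rounds, make their induced subgraphs and $\poly(S)$ further words known to all
their members. Second, a maximal independent set in a graph of degree $d$ can
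be computed deterministically in $O(d^2+\log^*n)$ rounds~\cite{Lin92}. We write
$\mu=\mu(G)$. This number appears only in the analysis.

Suppose that $V$ is partitioned into connected sets of at most $b$ vertices,
called \emph{nodes}. Let $H$ be a multigraph on the nodes, formed by some of
the edges of $G$ that join different nodes. Write $\nu(H)$ for the largest size
of a matching of $H$, so $\nu(H)\le\mu$. For $X\subseteq E(H)$, the number
$\mu(X)$ still refers to matchings in $G$.

Let $M$ be a matching of $H$. A graph is \emph{factor-critical} if deleting any
one vertex leaves a graph with a perfect matching. A \emph{blossom} is a set
$B$ of nodes with an edge set $E_B\subseteq E(H)$, such that $(B,E_B)$ is
factor-critical and $M\cap E_B$ covers all but one node of $B$. A single node
is a \emph{trivial} blossom. A blossom either is left by exactly one edge of
$M$, or contains exactly one node not covered by $M$. In the second case it is
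\emph{free}.

\begin{definition}\label{def:step}
A \emph{dual step} for $(H,M)$ consists of a partition of the nodes into
blossoms, called \emph{parts}, a value $\delta(Q)\in[-1,1]$ for each part $Q$,
and an exceptional set $X\subseteq E(H)$, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\delta(Q)\le0$ for every nontrivial part $Q$;
\item $\delta(Q)+\delta(Q')\ge0$ whenever distinct parts $Q,Q'$ are joined by
an edge that is in $M$ or is not in $X$.
\end{enumerate}
Its \emph{defect} is
\begin{equation}\label{eq:defect}
 2\mu(X)+\sum_{QQ'\in M}\bigl(\delta(Q)+\delta(Q')\bigr)
 +\sum_{Q\text{ free}}\bigl(1+\delta(Q)\bigr),
\end{equation}
where the first sum is over the edges of $M$ that join distinct parts.
\end{definition}

All terms of \eqref{eq:defect} are nonnegative. A step of Edmonds' algorithm
has values in $\{-1,0,1\}$ and defect zero. The goal of this section is the
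following lemma.

\begin{lemma}[Dual Step]\label{lem:step}
Given $H$, $M$ and $0<\gamma\le1$, in $\poly(b/\gamma)\cdot\tau$ rounds one can
compute a matching $M'$ of $H$ that covers every node covered by $M$, and a
dual step for $(H,M')$ of expected defect at most $\gamma\mu$. Every part has
$\poly(b/\gamma)$ vertices, and all values are multiples of
$1/\lceil22/\gamma\rceil$.
\end{lemma}

We first note that a small defect certifies a nearly maximum matching.

\begin{lemma}\label{lem:certificate}
Every dual step for $(H,M)$ has defect at least $2(\nu(H)-|M|)$.
\end{lemma}

\begin{proof}
Put $p(Q)=(1+\delta(Q))/2$. Let $N$ be a maximum matching of $H$ with its edges
in $X$ removed, so $|N|\ge\nu(H)-\mu(X)$. Charge a part $Q$ one unit for each
edge of $N$ inside it, and $p(Q)$ for each edge of $N$ leaving it. By~(ii), the
total charge is at least $|N|$.

Let $Q$ have $q$ nodes, and let $k$ edges of $N$ leave it. We claim that its
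charge is at most $(q-1)/2+p(Q)$. This is clear if $k\le1$, since $q$ is odd.
If $k\ge2$, then $Q$ is nontrivial, so $p(Q)\le1/2$, and the charge is at most
$(q-k)/2+kp(Q)\le(q-1)/2+p(Q)$. Summed over all parts, these bounds equal $|M|$
plus half of the two sums in~\eqref{eq:defect}.
\end{proof}

\subsection{The Search}

The search has an integer parameter $h\ge2$. Set
\[
 L=h^2,\qquad S=S(h)=bL(h+2),\qquad J=\lceil4h^2S^2/c\rceil,\qquad I=hL+1 .
\]

\paragraph{Trees and labels.}
We maintain node-disjoint alternating trees. A tree consists of \emph{outer}
blossoms and \emph{inner} nodes. Its root is a free outer blossom. The children
of an outer blossom are inner nodes, attached by edges not in $M$. An inner
node has exactly one child, an outer blossom, attached by an edge of $M$. We
identify a tree over time by its free node. A node that is in no tree is either
\emph{unreached} or \emph{dead}, and the unreached nodes form pairs matched by
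$M$. Initially each free node is a tree, and all other nodes are unreached. A
\emph{unit} is a tree or an unreached pair.

Each inner node $v$ has a label $\ell(v)\in\{1,\dots,h\}$, and each unreached
node has label $h+1$. The label $\ell(B)$ of an outer blossom is the label of
its parent, or $0$ if $B$ is a root.

Edges may \emph{expire}. An expired edge keeps any role it has in a tree or a
blossom. An unexpired edge of $H$ is
\begin{itemize}
\item a \emph{bridge} if it joins two distinct outer blossoms;
\item an \emph{open edge of $B$} if it joins an outer blossom $B$ to an inner
or unreached node $v$ with $\ell(v)>\ell(B)+1$.
\end{itemize}
An outer blossom is \emph{unfinished} if it has an open edge, and
\emph{finished} otherwise. We will show that the unfinished blossoms of a tree
lie on one path from the root. The deepest of them is the \emph{tip} of the
tree. A tree is \emph{small} if it has at most $L$ nodes.

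\paragraph{Operations.}
There are two operations.

\emph{Augment} applies to two trees joined by a bridge. The bridge and the tree
paths from its ends to the roots form an augmenting path. Exchange the matched
and unmatched edges on this path. Then use factor-criticality to rematch the
inside of each blossom on the path. Now $M$ has one more edge and covers all
nodes of both trees. These nodes become dead, and the two trees cease to exist.

\emph{Overtake} applies to an open edge from the tip $B$ of a small tree to a
node $v$. Make $v$ a child of $B$ through this edge, and set
$\ell(v)=\ell(B)+1$. If $v$ was inner, it brings its subtree along. If $v$ was
unreached, its mate becomes its child, as a trivial outer blossom. Then, while
the tree contains a bridge, contract the cycle that the bridge closes. This is
an odd cycle of outer blossoms and inner nodes. An odd cycle of factor-critical
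graphs is factor-critical, so the result is a blossom. It takes the place of
the topmost blossom of the cycle and inherits the other children of the
blossoms on the cycle.

\begin{algorithm}[H]
\caption{$\textsc{Search}(h)$}\label{alg:search}
\begin{algorithmic}[1]
\For{epoch $i=1,\dots,I+1$}
 \For{$J$ iterations}
  \State $F\gets$ the set of bridges
  \State If $i\le I$, add to $F$ the open edges of the tips of all small trees
  \State Run the coarse matcher on $F$, obtaining $N$
  \State Choose $N'\subseteq N$ such that each unit meets at most one edge of $N'$
  \ForAll{$e\in N'$ in parallel}
   \If{$e$ joins two trees that have a bridge between them}
    \State Augment along such a bridge
   \Else
    \State Overtake along $e$
   \EndIf
  \EndFor
  \State Every edge that has now been in $F$ in $J$ iterations in total expires
 \EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

We will show that a unit has at most $S$ vertices, so it meets at most $S$
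edges of $N$. In the randomized case, each unit picks one of these edges
uniformly, and $N'$ consists of the edges picked by all the units they meet. In
the deterministic case, $N'$ is a maximal independent set in the graph on $N$
in which two edges are adjacent if they meet a common unit. This graph has
degree less than $2S$. In both cases,
\begin{equation}\label{eq:progress}
 \E\bigl[\,|N'|\bigm|F\,\bigr]\ge c\,\mu(F)/S^2 .
\end{equation}

\subsection{Analysis of the Search}

\paragraph{Invariants.}
Labels of nodes only decrease, and a node that is outer or dead never becomes
inner or unreached again. Hence, as long as an outer blossom keeps its nodes
and its label, its set of open edges can only shrink. In an overtake of $v$,
the only outer blossom that is new or has a new label is the one that finally
contains the mate of $v$. We therefore have the following property.
\begin{equation}\label{eq:one}
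 \parbox{0.85\linewidth}{An overtake creates at most one newly unfinished
 blossom, and this blossom lies in the overtaking tree. No other event creates
 one.}
\end{equation}
The operations of an iteration act on disjoint units. None of them affects
whether another one applies, so we may analyze them one at a time.

\begin{lemma}\label{lem:invariants}
The following hold initially and after every operation.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The labels of inner nodes strictly increase along every path from a root.
\item No bridge has both ends in the same tree.
\item The unfinished blossoms of a tree lie on one path from the root.
\item The subtree of an inner node $u$ has at most $L(h+2-\ell(u))$ nodes, and
every tree has at most $L(h+2)$ nodes.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements hold initially, and augmentations and expirations preserve them.
Consider an overtake of $v$ from the tip $B$. The old label of $v$ is at least
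$\ell(B)+2$. So $v$ is not an ancestor of $B$ by~(a), and the new label of $v$
is at most $h$. Thus the operation is well defined. It preserves~(a), since the
label of $v$ decreases to $\ell(B)+1$, and a contraction only removes inner
nodes from paths.

For (b) and (c), suppose first that $v$ was unreached, and let $B'$ be the
outer blossom containing its mate. Before any contraction, every bridge inside
the tree meets $B'$, and every unfinished blossom of the tree is $B'$ or an
ancestor of $B'$. A contraction enlarges $B'$ and leaves the other surviving
outer blossoms unchanged, so it preserves both statements. This gives (b)
and~(c).

Now suppose that $v$ was inner. If it was in the same tree, the outer blossoms
of the tree do not change. If it was in another tree, the two trees had no
bridge between them. In both cases (b) holds and nothing is contracted. The
unfinished blossoms in the moved subtree lie on one path that starts at the
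child of $v$. This subtree now hangs below $B$, and all other unfinished
blossoms of the overtaking tree lie on the path from the root to $B$. So (c)
holds there. It clearly still holds in a tree that lost the subtree.

For (d), the only subtrees that gain nodes are those of the ancestors $u$ of
$B$ and the whole tree, for which we put $\ell(u)=0$. Before the operation, each
of them has at most $L$ nodes, since the tree is small. It gains at most
$L(h+2-\ell)$ nodes, where $\ell\ge\ell(u)+2$ is the old label of $v$. This
includes the unreached case, because $2\le L$. So the bound holds afterwards.
Contractions do not change the set of nodes below a surviving inner node.
\end{proof}

By (d), every unit is a connected set of at most $S$ vertices. In each
iteration, every vertex tells its neighbors its unit, blossom, type and label.
Each vertex can then classify its edges, and each tree can find its tip. The
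endpoints of an edge keep its counter. An operation is computed inside a
connected set of at most $2S$ vertices. Hence an iteration takes
$\poly(S)\cdot\tau$ rounds, and the search takes $\poly(bh)\cdot\tau$ rounds.

\paragraph{Expired edges and unfinished blossoms.}
For each edge of the initial matching, at most one end is ever overtaken, and
its label decreases at most $h$ times. So there are at most $h\mu$ overtakes.
There are at most $\mu$ augmentations, and hence at most $2h\mu$ operations.

\begin{lemma}\label{lem:expired}
The set $X_0$ of expired edges at the end of the search satisfies
$\E[\mu(X_0)]\le\mu/(2h)$.
\end{lemma}

\begin{proof}
Let $F_t$ be the set $F$ in iteration $t$. Each edge of $N'$ causes one
operation, so \eqref{eq:progress} gives $\sum_t\E[\mu(F_t)]\le2h\mu S^2/c$.
Let $Y$ be a maximum matching in $X_0$. Each of its edges lies in $J$ of the
sets $F_t$. Therefore $J|Y|\le\sum_t|Y\cap F_t|\le\sum_t\mu(F_t)$. Take
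expectations and use $J\ge4h^2S^2/c$.
\end{proof}

\begin{lemma}\label{lem:unfinished}
At the end of the search there are no bridges, and there are at most $9\mu/h$
unfinished blossoms.
\end{lemma}

\begin{proof}
The last epoch has no overtakes, so it creates no bridges. A bridge present at
its end would have been in $F$ in all its $J$ iterations, and would have
expired.

Let $U$ be the number of trees that have an unfinished blossom at the end. A
tree with no unfinished blossom cannot overtake, so by \eqref{eq:one} it never
gets one. Hence each of these $U$ trees has a tip at all times. For each of
them and each of the first $I$ epochs, one of the following cases occurs.
\begin{enumerate}
\item The tree is not small at the start of the epoch. It then has at least $L$
matched nodes. So this case occurs for at most $2\mu/L$ trees per epoch.
\item The tree takes part in an operation during the epoch. An operation
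involves at most two trees, so this case occurs at most $4h\mu$ times in total.
\item The tree is small and unchanged throughout the epoch. Then the blossom
that was its tip at the start is finished at the end. Otherwise one of its open
edges would have been in $F$ in all $J$ iterations, and would have expired.
\end{enumerate}
In the third case, charge the last event that made this blossom unfinished.
This is either an overtake or the initialization of one of the $U$ trees. By
\eqref{eq:one}, no event is charged twice, so the case occurs at most $h\mu+U$
times. Altogether,
\[
 IU\le2I\mu/L+5h\mu+U .
\]
Since $I=hL+1\le2hL$, this gives $U\le9\mu/L$. The unfinished blossoms of one
tree have distinct labels in $\{0,\dots,h-1\}$, by
Lemma~\ref{lem:invariants}(a) and~(c). So there are at most $hU\le9\mu/h$
unfinished blossoms.
\end{proof}

\paragraph{The dual step.}
We now read off a dual step from the labels.

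\begin{lemma}\label{lem:search}
Let $A$ be the number of augmentations made by $\textsc{Search}(h)$. The final
state determines a dual step for $H$ and the final matching, with expected
defect at most $11\mu/h+4S(h)\,\E[A]$.
\end{lemma}

\begin{proof}
The parts are the outer blossoms and the remaining single nodes. Let $X$
consist of $X_0$ and all edges of $H$ with a dead end. Define
\[
 \delta(Q)=
 \begin{cases}
 -1+\ell(Q)/h & \text{if $Q$ is a finished outer blossom},\\
 1-(\ell(Q)-1)/h & \text{if $Q$ is an inner or unreached node},\\
 0 & \text{if $Q$ is an unfinished outer blossom or a dead node}.
 \end{cases}
\]
Condition (i) of Definition~\ref{def:step} is clear. Only finished outer
blossoms have negative values. Consider an edge not in $X$ that leaves such a
blossom $B$. It is neither a bridge nor open. So its other end is an inner or
unreached node $v$ with $\ell(v)\le\ell(B)+1$, and $\delta(B)+\delta(v)\ge0$.

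An edge of $M$ between distinct parts joins two dead nodes, two unreached
nodes, or an inner node and its child. In the first two cases the values sum to
$0$. In the third case they sum to $1/h$ if the child is finished, and to a
number in $[0,1]$ otherwise. This proves condition~(ii).

The free parts are the roots. For a root, $1+\delta(Q)$ is $0$ if it is
finished and $1$ otherwise. So by Lemma~\ref{lem:unfinished}, the two sums in
\eqref{eq:defect} add up to at most $\mu/h+9\mu/h$. The dead nodes contain at
most $2SA$ vertices, so $2\mu(X)\le2\mu(X_0)+4SA$. Now apply
Lemma~\ref{lem:expired}.
\end{proof}

\subsection{Repeating the Search}

The vertices cannot tell whether a search made few augmentations. We therefore
first bring the matching so close to maximum that the last search cannot make
many.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $h_1=\lceil22/\gamma\rceil$, $h_0=\lceil48S(h_1)/\gamma\rceil$ and
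$k=4h_0S(h_0)$. Run $\textsc{Search}(h_0)$ $k$ times, and then run
$\textsc{Search}(h_1)$. Each run starts from the current matching, with new
trees, labels and counters.

Let $g_j=\nu(H)-|M|$ after $j$ runs, so $\mu\ge g_0\ge g_1\ge\dots\ge0$. For
$j\le k$, Lemmas~\ref{lem:certificate} and~\ref{lem:search} give
\[
 2\E[g_j]\le11\mu/h_0+4S(h_0)\,\E[g_{j-1}-g_j].
\]
Summing over $j$ gives $2k\,\E[g_k]\le11k\mu/h_0+4S(h_0)\mu=12k\mu/h_0$. Thus
$\E[g_k]\le6\mu/h_0$. The last run makes at most $g_k$ augmentations, so its
dual step has expected defect at most
\[
 11\mu/h_1+24S(h_1)\mu/h_0\le\gamma\mu .
\]
Augmentations never uncover a node, and all parameters are $\poly(b/\gamma)$.
\end{proof}

\section{Weighted Matching for Bounded Aspect Ratio}\label{sec:bounded}

We now use fractional dual steps in a primal--dual algorithm.

\begin{theorem}\label{thm:bounded}
Suppose that all weights lie in $[\lambda,R\lambda]$, where $\lambda$ and $R$
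are known to the vertices. For every $0<\eps\le1/2$, a matching of expected
weight at least $(1-\eps)\mu_w(G)$ can be computed in
$\poly(R/\eps)\cdot\tau$ rounds.
\end{theorem}

\subsection{The Primal--Dual Algorithm}

Let $b=\lceil7R/\eps\rceil$ and $P=b^3$. Scale the weights so that they lie in
$[P/R,P]$. Then
\begin{equation}\label{eq:opt}
 \mu_w(G)\ge\mu P/R .
\end{equation}

The algorithm maintains a matching $M$ of $G$, a dual $y(v)$ for each vertex,
and a laminar family $\Omega$ of odd vertex sets, each of size between $3$ and
$b$. Every $B\in\Omega$ has a dual $z(B)$, which is a positive even integer.
All other sets have $z=0$. The \emph{children} of $B$ are the maximal members
of $\Omega$ properly contained in $B$, together with the vertices of $B$ in no
such member. We store a set $E_B$ of edges that forms a factor-critical graph
on the children.

Each edge also has two corrections to its weight. The correction $a(e)$
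collects rounding errors, and $x(e)\ge0$ collects the slack gained while $e$ is
matched. For $e=uv$, define
\[
 yz(e)=y(u)+y(v)+\sum_{B\in\Omega:\ u,v\in B}z(B),\qquad
 \slack(e)=yz(e)-w(e)-a(e)-x(e).
\]
An edge is \emph{tight} if its slack is less than $2$. Negative slack is
allowed. We maintain two invariants.
\begin{enumerate}[label=\textup{(I\arabic*)}]
\item For every $B\in\Omega$, exactly $(|B|-1)/2$ edges of $M$ lie inside $B$.
\item All edges of $M$ and of the sets $E_B$, $B\in\Omega$, are tight.
\end{enumerate}

Given $B\in\Omega$ and $u\in B$, we can \emph{rematch $B$ around $u$} as
follows. Take a perfect matching in $E_B$ of all children other than the one
containing $u$. Then recursively rematch each child around the end of its
matched edge, and rematch the remaining child around $u$. This gives a perfect
matching of $B\setminus\{u\}$ that uses only stored edges and satisfies (I1)
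for all members of $\Omega$ inside $B$.

Initially $M=\Omega=\emptyset$, $a=x=0$, and $y(v)=P$ for all $v$. The
algorithm runs $P$ phases and returns $M$. A phase has five steps.

\begin{enumerate}
\item \textbf{Contract.} The nodes are the maximal members of $\Omega$ and the
vertices in no member. Let $H$ consist of the tight edges between distinct
nodes. By (I1) and (I2), $M$ induces a matching of $H$.

\item \textbf{Search.} Apply Lemma~\ref{lem:step} with $\gamma=1/b$. Replace
the edges of $M$ between nodes by the new matching. Rematch each covered node
around the end of its matched edge. Free nodes are not changed. From now on we
view each part $Q$ of the dual step as a set of vertices. It contains exactly
$(|Q|-1)/2$ edges of $M$.

\item \textbf{Skip large parts.} Set $\delta(Q)=0$ for every part with more
than $b$ vertices.

\item \textbf{Move the vertex duals.} Add $\delta(Q)$ to $y(v)$ for every part
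$Q$ and every $v\in Q$. For every $e\in M$ between distinct parts $Q,Q'$, add
$\delta(Q)+\delta(Q')$ to $x(e)$.

\item \textbf{Round the blossom duals.} For every part $Q$ with $|Q|>1$ and
$\delta(Q)\ne0$, choose $\zeta\in\{0,-2\sgn\delta(Q)\}$ to minimize
\[
 \sum_{e\in E(G[Q])}\bigl(a(e)+\zeta+2\delta(Q)\bigr)^2 .
\]
Add $\zeta$ to $z(Q)$, and add $\zeta+2\delta(Q)$ to $a(e)$ for every edge $e$
of $G[Q]$. If $z(Q)$ has become positive, insert $Q$ into $\Omega$ with the
edge set of its blossom in $H$. If it has become zero, remove $Q$ from
$\Omega$.
\end{enumerate}

A part with more than $b$ vertices is a nontrivial blossom of $H$. So Step~3
only raises values, and the result is still a dual step. Such a part contains
at least $b/2$ edges of $M$, and it adds at most $1$ to the defect. Let $D_t$
be the defect in phase $t$ after Step~3. Then
\begin{equation}\label{eq:phase}
 \E[D_t]\le\mu/b+2\mu/b=3\mu/b .
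\end{equation}

Apart from the call to Lemma~\ref{lem:step}, every step is computed inside the
parts or by the two ends of an edge. The numbers $y,z,a,x$ have $O(\log b)$
bits. So the algorithm takes $\poly(b)\cdot\tau$ rounds.

\subsection{Analysis of the Primal--Dual Algorithm}

\paragraph{Approximate feasibility.}
Let $X_t$ be the exceptional set of phase $t$.

\begin{lemma}\label{lem:feasible}
After each phase, $\Omega$ and $z$ have the stated form, \textup{(I1)} and
\textup{(I2)} hold, and $y\ge0$. A vertex covered by $M$ stays covered. At the
end, every edge satisfies
\[
 \slack(e)\ge-2\,|\{t:e\in X_t\}| .
\]
\end{lemma}

\begin{proof}
Step~2 preserves (I1) and uses only tight edges. It uncovers no vertex, because
covered nodes stay covered and free nodes are not changed.

If $z(Q)$ decreases in Step~5, then $\delta(Q)>0$. So $Q$ is a single node with
more than one vertex, that is, a maximal member of $\Omega$, and $z(Q)\ge2$
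beforehand. Thus $z$ stays even and nonnegative, and only maximal members are
removed. A new member has at most $b$ vertices, its children are the nodes it
contains, and it satisfies (I1). Its edges belong to $H$, so they are tight.
Each $y(v)$ starts at $P$ and drops by at most $1$ per phase, so $y\ge0$.

Consider the change of slack in Steps~4 and~5. For an edge inside a part $Q$,
both $yz(e)$ and $a(e)$ change by $\zeta+2\delta(Q)$. For an edge of $M$
between parts, both $yz(e)$ and $x(e)$ change by $\delta(Q)+\delta(Q')$. So
these edges keep their slack, which proves (I2). The slack of any other edge
changes by $\delta(Q)+\delta(Q')\ge-2$. If the edge was not tight, its slack
stays nonnegative. If it was tight, then it belongs to $H$, and its slack does
not decrease unless it is in $X_t$. All slacks are nonnegative initially, so
the last claim follows.
\end{proof}

\paragraph{Rounding errors.}

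\begin{lemma}\label{lem:rounding}
At the end, every matching $N$ of $G$ satisfies
$\sum_{e\in N}|a(e)|\le b^2\mu$.
\end{lemma}

\begin{proof}
Consider a part $Q$ in Step~5, and put $s=|\delta(Q)|$. Suppose that we took
$\zeta=-2\sgn\delta(Q)$ with probability $s$, and $\zeta=0$ otherwise. Then
$\zeta+2\delta(Q)$ would have mean $0$ and variance $4s(1-s)\le1$. So the
better of the two choices increases $\sum_ea(e)^2$ by at most
\[
 |E(G[Q])|\le b\,(|Q|-1)/2 .
\]
The parts are disjoint, and $Q$ contains $(|Q|-1)/2$ edges of $M$. Hence a
phase increases the sum by at most $b\mu$. At the end,
$\sum_ea(e)^2\le Pb\mu=b^4\mu$. Since $|N|\le\mu$, the Cauchy--Schwarz
inequality gives the claim.
\end{proof}

\paragraph{Approximation ratio.}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $M^*$ be a maximum weight matching. Consider the final state, and let $V_0$
be the set of vertices not covered by $M$. We extend $y$, $yz$, $a$ and $x$ to
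sets by summation. Put
\[
 \Phi=y(V)+\sum_{B\in\Omega}z(B)\,\frac{|B|-1}{2}.
\]
Since $y,z\ge0$, we have $\Phi\ge yz(M^*)$. Lemma~\ref{lem:feasible} and
$x\ge0$ then give
\[
 \Phi\ge w(M^*)+a(M^*)-2\sum_t\mu(X_t).
\]
On the other hand, (I1) and (I2) give
\[
 \Phi=yz(M)+y(V_0)\le w(M)+a(M)+x(M)+2\mu+y(V_0).
\]

The total increase of $x$ in a phase is the first sum in~\eqref{eq:defect}. A
vertex $v\in V_0$ was uncovered throughout. So in each phase $t$ it was the
only uncovered vertex of a free part $Q_t$, and
$y(v)=\sum_t(1+\delta(Q_t))$. Thus $y(V_0)$ is at most the total, over all
phases, of the second sum in~\eqref{eq:defect}. It follows that
\[
 2\sum_t\mu(X_t)+x(M)+y(V_0)\le\sum_tD_t .
\]
Combining these bounds with Lemma~\ref{lem:rounding} and \eqref{eq:phase}, we
get
\[
 w(M^*)-\E[w(M)]\le2b^2\mu+2\mu+3P\mu/b\le7b^2\mu .
\]
By \eqref{eq:opt}, this is at most $(7R/b)\,\mu_w(G)\le\eps\mu_w(G)$.
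\end{proof}

\section{Distributed Weight Reduction}\label{sec:weights}

It remains to remove the dependence on the aspect ratio. We first make it
polylogarithmic, and then eliminate it.

\subsection{Composing Weight Windows}

We need the standard fact that two matchings can be merged locally.

\begin{lemma}[Merging]\label{lem:merge}
Given matchings $A$ and $B$ and $0<\eta\le1/2$, in $\poly(\eta^{-1})\cdot\tau$
rounds one can compute a matching in $A\cup B$ of expected weight at least
$(1-\eta)\mu_w(A\cup B)$.
\end{lemma}

\begin{proof}
The graph $A\cup B$ consists of paths and cycles. We delete edges so that all
components are short, and then solve each component exactly.

In the randomized case, let $k=\lceil(2/\eta)\ln(4/\eta)\rceil$. Delete each
edge independently with probability $\eta/2$, and then delete all components
with more than $2k$ edges. An edge is lost in the second stage only if the next
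$k$ edges on one of its sides survive the first. This has probability at most
$2(1-\eta/2)^k\le\eta/2$. So each edge survives with probability at least
$1-\eta$.

In the deterministic case, let $k=\lceil2/\eta\rceil$. Choose a maximal set of
edges with pairwise distance more than $k$ in the line graph of $A\cup B$. This
is a maximal independent set in a graph of degree at most $2k$. Between two
consecutive chosen edges there are at least $k$ and at most $2k$ other edges.
Delete the lightest of them. The remaining components have $O(k)$ edges, and
the deleted weight is at most $w(A\cup B)/k\le\eta\,\mu_w(A\cup B)$.
\end{proof}

Suppose that all weights are at least $1$. Let $G_{[i,j]}$ be the subgraph of
edges with weight in $[2^i,2^{j+1})$, and write $G_i=G_{[i,i]}$ and
$G_{\le i}=G_{[0,i]}$.

\begin{lemma}[{\cite[Lemmas 1.2 and 2.2]{Che26a}}]\label{lem:chen}
Let $i\ge0$, $r\ge1$ and $0\le\rho\le1$. If $C$ is a matching of $G_{\le i-1}$
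and $M$ is a $(1-\rho)$-MWM of $G_{[i-r,i]}$, then
\[
 \mu_w(C\cup M)-w(C)\ge\mu_w(G_{\le i})-\mu_w(G_{\le i-1})
 -\rho\,\mu_w(G_{[i-r,i]})-2^{2-r}\mu_w(G_i).
\]
Moreover, $\sum_{i\ge0}\mu_w(G_i)\le5\mu_w(G)$.
\end{lemma}

\begin{lemma}\label{lem:block}
Suppose that all weights lie in $[\lambda,2^q\lambda)$, where $\lambda$ and the
integer $q\ge1$ are known to the vertices. For every $0<\eps\le1/2$, a matching
of expected weight at least $(1-\eps)\mu_w(G)$ can be computed in
$\poly(q/\eps)\cdot\tau$ rounds.
\end{lemma}

\begin{proof}
Scale so that $\lambda=1$. Let $r=\lceil\log(40/\eps)\rceil$,
$\eta=\eps/(4q)$ and $C_{-1}=\emptyset$. For $i=0,\dots,q-1$ in turn, apply
Theorem~\ref{thm:bounded} with accuracy $\eta$ to $G_{[i-r,i]}$, whose aspect
ratio is at most $2^{r+1}=O(\eps^{-1})$. Merge the resulting matching $M_i$
with $C_{i-1}$, also with accuracy $\eta$, to obtain $C_i$.

For each outcome, apply Lemma~\ref{lem:chen} with $\rho$ equal to the relative
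error of $M_i$. Since $\E[\rho]\le\eta$, taking expectations gives
\[
 \E[w(C_i)-w(C_{i-1})]\ge\mu_w(G_{\le i})-\mu_w(G_{\le i-1})
 -2^{2-r}\mu_w(G_i)-2\eta\,\mu_w(G).
\]
Summing over $i$, we obtain
$\E[w(C_{q-1})]\ge(1-20\cdot2^{-r}-2q\eta)\mu_w(G)\ge(1-\eps)\mu_w(G)$.
\end{proof}

\subsection{Putting Everything Together}

We finish with the shifting argument of Gupta and Peng~\cite{GP13}. The
vertices cannot find out which shift is best, so we merge the results of all
shifts.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $k=\lceil7/\eps\rceil$. An edge has \emph{level} $j$ if its weight lies in
$[k^j,k^{j+1})$. For each $s\in\{0,\dots,k-1\}$ in turn, we compute a matching
$N_s$ as follows.

Omit the levels congruent to $s$ modulo $k$. The remaining levels form
\emph{blocks} of at most $k-1$ consecutive levels. Apply Lemma~\ref{lem:block}
to every block, with $q=\lceil k\log k\rceil$ and accuracy $1/k$. The blocks
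are edge-disjoint, and the algorithm for a block communicates only over the
edges of that block. So all blocks run in parallel. Let $Y$ be the union of the
resulting matchings. In one more round, remove each edge of $Y$ that shares an
endpoint with an edge of $Y$ from a higher block. What remains is the matching
$N_s$.

An edge $e\in Y$ meets at most two edges of $Y$ in the $d$-th block below its
own. Each of them has weight at most $k^{-d}w(e)$, since $d$ omitted levels lie
in between. So the removed weight is at most $2w(Y)/(k-1)\le4w(Y)/k$. For some
$s$, the omitted levels carry at most a $1/k$ fraction of the weight of a fixed
maximum weight matching. For this $s$,
\[
 \E[w(N_s)]\ge(1-4/k)(1-1/k)^2\mu_w(G)\ge(1-6/k)\mu_w(G).
\]

Finally, merge $N_0,\dots,N_{k-1}$ one after another with accuracy $1/k^2$.
Since $\mu_w(A\cup B)\ge\max\{w(A),w(B)\}$, the result has expected weight at
least $(1-1/k)\max_s\E[w(N_s)]\ge(1-\eps)\mu_w(G)$. The total number of rounds
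is $\poly(k)\cdot\tau$.
\end{proof}

\subsection{Applications}\label{sec:applications}

We now insert known coarse matchers. The table compares the resulting bounds
with earlier \CONGEST{} algorithms for general weighted graphs.

\begin{center}
\small
\begin{tabular}{@{}llll@{}}
\toprule
Ratio & Rounds & Type & Reference\\
\midrule
$1/2-\eps$ & $O_\eps(\log\Delta/\log\log\Delta)$ & Randomized & \cite{BCGS17}\\
$2/3-\eps$ & $O_\eps(\log W+\log^2\Delta+\log^*n)$ & Deterministic & \cite{AKO18}\\
$1-\eps$ & $\poly(\eps^{-1},\log n)$ & Deterministic & \cite{HS23}\\
\midrule
$1-\eps$ & $\poly(\eps^{-1})\cdot\log\Delta/\log\log\Delta$ & Randomized
 & Theorem~\ref{thm:main}(i)\\
$1-\eps$ & $\poly(\eps^{-1})\cdot(\log^2\Delta+\log^*n)$ & Deterministic
 & Theorem~\ref{thm:main}(ii)\\
\bottomrule
\end{tabular}
\end{center}

\begin{lemma}[\cite{BCGS17}]\label{lem:randomized}
There is a randomized coarse matcher with $O(\log\Delta/\log\log\Delta)$
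rounds.
\end{lemma}

For completeness, Appendix~\ref{app:coarse} contains a short proof.

\begin{lemma}[\cite{Fis20}]\label{lem:deterministic}
There is a deterministic coarse matcher with $O(\log^2\Delta+\log^*n)$ rounds.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:reduction} to Lemmas~\ref{lem:randomized}
and~\ref{lem:deterministic}.
\end{proof}

For graphs of low arboricity, we first reduce the degree.

\begin{lemma}[{\cite[Lemma A.1]{Che26a}}]\label{lem:sparsifier}
Let $G$ have arboricity at most $\alpha$, and let $d>2\alpha$. Let every vertex
select its $d$ heaviest edges, or all its edges if it has fewer. Then the
subgraph $G'$ of edges selected by both ends satisfies
$\mu_w(G')\ge(1-2\alpha/d)\mu_w(G)$.
\end{lemma}

\begin{corollary}
If the vertices know an upper bound $\alpha\ge4$ on the arboricity, then both
parts of Theorem~\ref{thm:main} hold with $\alpha$ in place of $\Delta$.
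\end{corollary}

\begin{proof}
Compute $G'$ in one round with $d=\lceil4\alpha/\eps\rceil$. It has degree at
most $d$. Apply Theorem~\ref{thm:main} to $G'$ with accuracy $\eps/2$.
\end{proof}

\appendix
\section{A Randomized Coarse Matcher}\label{app:coarse}

The following proof uses the acceleration idea of~\cite{BCS17,BCGS17}: in each
round, either the rate of an edge grows by a large factor, or one of its ends
fills up noticeably.

\begin{proof}[Proof of Lemma~\ref{lem:randomized}]
Let $K=\lceil\sqrt{\log\Delta}\,\rceil\ge2$. Each edge $e\in F$ has a rate
$p_e$, initially $1/\Delta$, and a value $f_e$, initially $0$. A vertex is
\emph{full} once the values of its edges sum to at least $1$. An edge is
\emph{alive} in a round if neither end is full at the start of the round. A
vertex is \emph{busy} in a round if the rates of its alive edges sum to more
than $1/K$. In each round, every alive edge adds $p_e$ to $f_e$. If neither end
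is busy, it then multiplies $p_e$ by $K$. This needs $O(1)$ bits of
communication per edge.

By induction, the rates of the alive edges at a vertex always sum to at most
$1$. So the values at a vertex sum to at most $2$. A vertex is busy in at most
$K$ rounds, and a rate is multiplied at most $\log_K\Delta$ times. Hence an
edge is alive in at most $2K+\log_K\Delta=O(\log\Delta/\log\log\Delta)$ rounds.
After that, the full vertices cover $F$, so $\sum_ef_e\ge\mu(F)/2$.

Mark each edge independently with probability $f_e/8$, and output the marked
edges that meet no other marked edge. A marked edge meets another with
probability at most $4/8$. So the expected size of the output is at least
$\sum_ef_e/16\ge\mu(F)/32$.
\end{proof}

\end{document}
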